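\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}
\title[Partial sums of the Hardy--Littlewood series]{The maximal order of the partial sums of the Hardy--Littlewood series and of its M\"obius analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The sums $\sum_{n\le N}n^{-1}\sin(x/n)$ are considered with no restriction on the real number $x$. Their supremum is shown to be of exact order $\sqrt{\log N}$, so that the construction given by Hardy and Littlewood in 1936 is best possible. It is also shown that $\sup_x|\sum_{n\le N}\mu(n)e^{2\pi ix/n}|$ is of exact order $N/\sqrt{\log N}$, and the corresponding problem is solved for the series that governs the mean value of Euler's function. The proofs rest on a description of those $x$ for which a multiplicative function can correlate with $e^{2\pi ix/n}$.
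\end{abstract}
\maketitle

\section{Introduction}
Phases of the form $x/n$ occur throughout the theory of Lambert series and divisor functions. The simplest series built from them is
\[
Q(x):=\sum_{n=1}^{\infty}\frac1n\sin\frac xn .
\]
Hardy and Littlewood \cite{hl} discovered that it is unbounded.
\begin{theorem}\label{thl}
As $x\to\infty$, we have $Q(x)=\Omega\big(\sqrt{\log\log x}\big)$.
\end{theorem}
In the other direction, Flett \cite{flett} showed that $Q(x)\ll(\log x)^{3/4+\varepsilon}$, and the method of Vinogradov and Korobov, as developed by Walfisz \cite{wal}, lowers the exponent to $2/3$. See \cite{abk,gs,kuz} for later work on this function.

Write $e(t):=e^{2\pi it}$ and $\psi(t):=t-\lfloor t\rfloor-\frac12$. A M\"obius analogue of $Q$ appears in the classical formula
\begin{equation}\label{phi}
E(x):=\sum_{n\le x}\varphi(n)-\frac{3x^2}{\pi^2}=-x\sum_{n\le x}\frac{\mu(n)}{n}\psi\Big(\frac xn\Big)+O(x).
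\end{equation}
Montgomery \cite{mon} proved the following result, and conjectured that it remains true without the square root.
\begin{theorem}\label{tmon}
As $x\to\infty$, we have $E(x)=\Omega_{\pm}\big(x\sqrt{\log\log x}\big)$.
\end{theorem}
Both theorems come from choosing $x$ in a residue class that makes the first $N$ terms of the series as large as $\sqrt{\log N}$, where $N$ is roughly $\log x$. In both, half of the primes up to $N$ are used. This raises the question of whether a better residue class exists, that is, of how large the partial sums can be when $x$ is arbitrary. The method of Vinogradov says nothing about this, since it requires $\log N\gg(\log x)^{2/3}$, and we have found no uniform bound in the literature other than the trivial $O(\log N)$.

We answer the question for both series.
\begin{theorem}\label{main1}
As $N\to\infty$,
\[
\sup_{x\in\mathbb R}\bigg|\sum_{n\le N}\frac1n\sin\frac xn\bigg|\asymp\sqrt{\log N}.
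\]
\end{theorem}
\begin{theorem}\label{main2}
Let $g$ be either of the functions $e$ and $\psi$. As $N\to\infty$,
\begin{align}
\sup_{x\in\mathbb R}\bigg|\sum_{n\le N}\mu(n)g\Big(\frac xn\Big)\bigg|&\asymp\frac{N}{\sqrt{\log N}},\label{m2a}\\
\sup_{x\in\mathbb R}\bigg|\sum_{n\le N}\frac{\mu(n)}{n}g\Big(\frac xn\Big)\bigg|&\asymp\sqrt{\log N}.\label{m2b}
\end{align}
\end{theorem}
The lower bounds follow from the constructions in \cite{hl,mon}; the upper bounds are what is new. Formula \eqref{m2a} may be compared with Davenport's theorem \cite{dav} that $\sum_{n\le N}\mu(n)e(nx)\ll_A N(\log N)^{-A}$ uniformly in $x$. By \eqref{m2b}, the terms of \eqref{phi} with $\log n=o((\log\log x)^2)$ contribute only $o(x\log\log x)$, whatever $x$ may be.

The main tool is an inverse theorem. For linear phases, Montgomery and Vaughan \cite{mv1} showed that a multiplicative function can correlate with $e(nx)$ only when $x$ is near a fraction with small denominator. For reciprocal phases, $x$ must instead be congruent to such a fraction modulo many primes. Throughout, fractions $\rho=r/s$ are in lowest terms with $s\ge1$. Given a real number $x$ and a large number $X$, we put
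\[
\LL:=\log X,\qquad B:=\LL^{60},\qquad \xi_\rho:=s\lfloor x\rfloor-r,
\]
\[
\lambda(\rho):=\sum_{\substack{p\le X\\ p\mid\xi_\rho}}\frac1p,\qquad
\cM_\rho:=\Big\{n\le X:\ \frac{n}{(n,\xi_\rho)}\le B\Big\}.
\]
\begin{theorem}\label{inv}
Let $0<\varepsilon<\frac12$, let $X$ be large in terms of $\varepsilon$, and let $x$ be real. There is a set $\cR$ of $O_\varepsilon(1)$ fractions, each satisfying
\begin{equation}\label{rcond}
s\le B,\qquad|\rho|\le BX,\qquad\lambda(\rho)\ge\tfrac{\varepsilon}{5}\log\LL,
\end{equation}
with the following property. Let $\cM:=\bigcup_{\rho\in\cR}\cM_\rho$. Then, for every multiplicative function $f$ with $|f|\le1$ and every integer $h$ with $1\le|h|\le\LL$,
\[
\sum_{\substack{n\le X\\ n\notin\cM}}f(n)e\Big(\frac{hx}{n}\Big)\ll_\varepsilon X\LL^{-1+\varepsilon}.
\]
\end{theorem}
As a by-product we obtain a bound for the complete series.
\begin{corollary}\label{cor}
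For every $\varepsilon>0$, we have $Q(x)\ll_\varepsilon(\log x)^{\varepsilon}$ as $x\to\infty$.
\end{corollary}
We do not determine the true order of $Q(x)$ or of $E(x)$; see Section 6.

The $z$-smooth part of $n$ is the largest divisor of $n$ whose prime factors are all at most $z$. We shall use three standard counts \cite[Chapter 0]{ht}, valid for $z\ge10$, $T\ge1$ and any set $\mathcal S$ of primes:
\begin{gather}
\#\{m\le T:\ p\mid m\Rightarrow p>z\}\ll T/\log z\qquad(T\ge z),\label{s1}\\
\#\{n\le X:\ \text{the $z$-smooth part of $n$ exceeds }T\}\ll XT^{-1/\log z}\log z,\label{s2}\\
\#\{k\le T:\ p\mid k\Rightarrow p\in\mathcal S\}\ll\frac{T}{\log 2T}\exp\bigg(\sum_{p\le T,\ p\in\mathcal S}\frac1p\bigg).\label{s3}
\end{gather}

The plan of the paper is as follows. Section 2 deals with the large values of a multilinear exponential sum. Theorem \ref{inv} is proved in Section 3. In Section 4, we estimate sums over the sets $\cM_\rho$ by a variant of Hal\'asz's inequality. Theorems \ref{main1} and \ref{main2} and Corollary \ref{cor} are deduced in Section 5, and Section 6 lists some open problems.

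\section{Large values of a multilinear sum}
In this section and the next, $f$ and $h$ are as in Theorem \ref{inv}, and implied constants may depend on $\varepsilon$. Replacing $x$ by $\lfloor x\rfloor$ changes our sums by $O(\LL^2)$, so we assume that $x$ is an integer. Put
\[
\eta:=\varepsilon/5,\qquad w:=\lceil200/\eta\rceil,\qquad\delta:=\LL^{-4},\qquad Y:=\LL^{200},
\]
\[
Z:=e^{\LL^{1-4\eta}},\qquad U:=e^{\LL^{1-3\eta}},\qquad D:=e^{\LL^{1-2\eta}},\qquad V:=e^{\LL^{1-\eta}}.
\]
In the list $\LL,Z,U,D,V,X$, each member exceeds any fixed power of the one before it. We write $n^*$ for $n$ divided by its $D$-smooth part.

All fractions considered have $|r|,s\le X^2$. If $\rho\ne\rho'$, then every common divisor of $\xi_\rho$ and $\xi_{\rho'}$ divides $rs'-r's$, and
\begin{equation}\label{delta}
0<|rs'-r's|\le2X^4 .
\end{equation}
Hence $\xi_\rho$ and $\xi_{\rho'}$ have $X^{o(1)}$ common divisors, they have at most $\LL$ common prime divisors above $Y$, and the reciprocals of their common prime divisors have sum $O(\log\log\LL)$.

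The letter $P$ denotes a number $2^iY\le Z$ with $i\ge0$, and $\cP$ is the set of primes in $(P,2P]$. Thus $|\cP|\ge P/\LL$. We call $\rho$ \emph{$\kappa$-rich at $P$} if at least $\kappa|\cP|$ primes of $\cP$ divide $\xi_\rho$.
\begin{lemma}\label{few}
\textup{(i)} If $P^{-1/4}\le\kappa\le1$, then fewer than $2/\kappa$ fractions are $\kappa$-rich at $P$.

\textup{(ii)} If $\kappa>0$ is fixed and $X$ is large, then fewer than $2/\kappa$ fractions satisfy $\lambda(\rho)\ge\kappa\log\LL$.
\end{lemma}
\begin{proof}
Otherwise take $\lceil2/\kappa\rceil$ such fractions and apply inclusion--exclusion to the corresponding sets of primes. In (i) this gives $|\cP|\ge2|\cP|-9P^{1/2}\LL$. In (ii) it gives $\sum_{p\le X}1/p\ge2\log\LL-O_\kappa(\log\log\LL)$. Both inequalities are false.
\end{proof}
Call $\rho$ \emph{admissible} if $s\le D$ and $|\rho|\le DX$. Let $\cR_0$ be the set of admissible fractions that are $(\delta/8)$-rich at some $P$. It does not depend on $f$ or $h$, and Lemma \ref{few} gives $|\cR_0|\le\LL^6$.

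For each $P$, let $\sigma_P:=\sum_{P<q\le Z^2}1/q$, where $q$ runs over primes. Then $\frac12\le\sigma_P\le\log\LL$, and $\nu(q):=1/(\sigma_Pq)$ is a probability measure on these primes.

The next lemma is the heart of the argument. Its first step uses high moments of sums of modular inverses, as in Karatsuba's work on short Kloosterman sums \cite{kar}. Its second step counts coincidences as in Gallagher's larger sieve \cite{gal2}; compare also the planar version of Helfgott and Venkatesh \cite{hv}.
\begin{lemma}\label{large}
Fix $P$ and a positive integer $v\le U$. Let $|c(p,q_1,\dots,q_w)|\le1$, with $c=0$ when $p\mid vq_1\cdots q_w$, and put
\[
F(y):=\frac1{|\cP|}\sum_{p\in\cP}\ \sum_{q_1,\dots,q_w}\nu(q_1)\cdots\nu(q_w)\,c(p,q_1,\dots,q_w)\,e\Big(\frac{hy}{vpq_1\cdots q_w}\Big).
\]
Then at most $X/U^4$ integers $m\le X$ satisfy
\[
|F(\lfloor x/m\rfloor)|\ge\delta,\qquad m/m^*\le V,\qquad m^*\nmid\xi_\rho\ \text{ for all }\rho\in\cR_0 .
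\]
\end{lemma}
\begin{proof}
Suppose that there are more. Put $\kappa:=P^{-1/4}$, and write $x=my_m+b_m$ with $0\le b_m<m$. Say that $\rho$ is \emph{attached} to $m$ if $\rho$ is admissible and $\kappa$-rich at $P$, and $m^*\mid\xi_\rho$. By Lemma \ref{few} and \eqref{delta}, at most $ZVX^{o(1)}$ of our integers $m$ have two fractions attached to them. Remove these and call the remaining set $\cB$, so that $|\cB|\ge X/(2U^4)$.

For $m\in\cB$, let $\cE(m):=\{p\in\cP:p\mid\xi_\rho\}$ if $\rho$ is attached to $m$, and let $\cE(m)$ be empty if no fraction is. An attached fraction cannot lie in $\cR_0$, and so
\begin{equation}\label{esmall}
|\cE(m)|<\delta|\cP|/8 .
\end{equation}

\emph{Step 1: $y_m$ lies in few classes modulo $p$.} Put
\[
K:=\lfloor\LL^\eta\rfloor,\qquad k:=\Big\lceil\frac{\log P}{198\log\LL}\Big\rceil .
\]
We have $K^w\ge\LL^{199}$ and $k\le\log P/(99\log\LL)\le\LL$. Therefore
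\begin{equation}\label{kk}
k!\,K^{-wk}\le1/P,\qquad(2/\delta)^{2k}\le\LL^{9k}\le P^{1/11}.
\end{equation}
Choose primes $q_{i,j}$, for $1\le i\le w$ and $1\le j\le K$, independently at random with law $\nu$. For $\bj=(j_1,\dots,j_w)\in\{1,\dots,K\}^w$, put $\Pi_\bj:=q_{1,j_1}\cdots q_{w,j_w}$, and let
\[
F_p(y):=K^{-w}\sum_{\bj}c(p,q_{1,j_1},\dots,q_{w,j_w})\,e\Big(\frac{hy}{vp\Pi_\bj}\Big).
\]
The mean of $F_p(y)$ over the sample and over $p\in\cP$ is $F(y)$.

Write $\bar a$ for $a^{p-2}$ modulo $p$. Let $R_p$ be the proportion of the tuples $(\bj_1,\dots,\bj_{2k})$ for which
\begin{equation}\label{cong}
\overline{\Pi}_{\bj_1}+\dots+\overline{\Pi}_{\bj_k}-\overline{\Pi}_{\bj_{k+1}}-\dots-\overline{\Pi}_{\bj_{2k}}\equiv0\pmod p .
\end{equation}
By \eqref{kk}, the tuples whose second half is a rearrangement of the first have proportion at most $1/P$. For any other tuple, since $k<p$, the left side of \eqref{cong} is a nonzero polynomial over $\mathbb F_p$ of degree $w$ in the independent variables $\bar q_{i,j}$. Each variable takes any given value with probability at most
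\[
2\max_a\sum_{\substack{P<n\le Z^2\\ n\equiv a\ (\mathrm{mod}\ p)}}\frac1n\ll\frac{\log Z}{P}.
\]
A nonzero polynomial of degree $w$, in independent variables whose atoms have mass at most $\theta$, vanishes with probability at most $w\theta$. (This is the Schwartz--Zippel lemma \cite{sch}; the usual induction on the number of variables applies unchanged.) Hence the expectation of $R_p$ is at most $\LL/P$.

Call a pair $(m,p)\in\cB\times\cP$ \emph{marked} if
\[
|F_p(y_m)|\ge\delta/2,\qquad R_p\le8\LL/(\delta P),\qquad p\notin\cE(m).
\]
For a random sample and a random pair, $|F_p(y_m)|$ is at most $1$ and has mean at least $\delta$. The first condition thus holds with probability at least $\delta/2$. Each of the other two fails with probability at most $\delta/8$, by Markov's inequality and \eqref{esmall}. We may therefore fix a sample for which a proportion at least $\delta/4$ of the pairs are marked.

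Put $n_0:=v\prod_{i,j}q_{i,j}\le U^{2w+1}$, and divide $\cB$ into classes according to $y_m$ modulo $n_0$. The classes with fewer than $\delta|\cB|/(8n_0)$ elements account for a proportion at most $\delta/8$ of the pairs. So there is a class $\cB'$ with $|\cB'|\ge XU^{-2w-6}$ such that a proportion at least $\delta/8$ of $\cB'\times\cP$ is marked. By the Chinese remainder theorem, for $m\in\cB'$ we have
\[
F_p(y_m)=K^{-w}\sum_\bj\gamma_{p,\bj}\,e\Big(\frac{h\bar vy_m\overline{\Pi}_\bj}{p}\Big),
\]
where $|\gamma_{p,\bj}|\le1$ and $\gamma_{p,\bj}$ does not depend on $m$. Orthogonality gives
\[
\sum_{b\ (\mathrm{mod}\ p)}\bigg|K^{-w}\sum_\bj\gamma_{p,\bj}\,e\Big(\frac{b\overline{\Pi}_\bj}{p}\Big)\bigg|^{2k}\le pR_p .
\]
A prime occurring in a marked pair does not divide $hv$. It follows that, for each $p$, the numbers $y_m$ with $m\in\cB'$ and $(m,p)$ marked occupy at most
\[
(2/\delta)^{2k}\cdot16\LL/\delta\le P^{1/11}\LL^6\le P^{1/8}
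\]
classes modulo $p$.

\emph{Step 2: many of the points $(m,b_m)$ are collinear.} Choose $m,m_0\in\cB'$ and $p\in\cP$ independently at random. By the Cauchy--Schwarz inequality, the probability that
\begin{equation}\label{coll}
(m,p)\text{ is marked}\qquad\text{and}\qquad y_m\equiv y_{m_0}\pmod p
\end{equation}
is at least $(\delta/8)^2P^{-1/8}\ge4\kappa$. Hence, for some $m_0$, there are at least $\kappa|\cB'|$ integers $m\ne m_0$ in $\cB'$ each of which satisfies \eqref{coll} for at least $2\kappa|\cP|$ primes. For such an $m$, put
\[
\rho_m:=\frac{mb_{m_0}-m_0b_m}{m-m_0},\qquad\text{so that}\qquad(m-m_0)(x-\rho_m)=mm_0(y_{m_0}-y_m).
\]
Every prime that satisfies \eqref{coll} and does not divide $m-m_0$ divides $\xi_{\rho_m}$. There are at least $2\kappa|\cP|-\LL\ge\kappa|\cP|$ of them, so $\rho_m$ is $\kappa$-rich at $P$. By Lemma \ref{few}, one fraction $\rho=r/s$ equals $\rho_m$ for at least $\kappa^2|\cB'|/2\ge2X/D$ of these $m$.

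For all of them, $(m,b_m)$ lies on the line through $(0,\rho)$ and $(m_0,b_{m_0})$. Let its slope be $a/d$, in lowest terms with $d\ge1$. The line has at least $2X/D+1$ lattice points in $[0,X]^2$, and so $d,|a|\le D/2$. Take any one of these $m$. From $d\rho=db_m-am$ we see that $s\mid d$ and $|\rho|\le DX$. Thus $\rho$ is admissible. Moreover,
\[
\frac ds\,\xi_\rho=d(x-\rho)=m(dy_m+a),
\]
and $(m^*,d)=1$, so $m^*\mid\xi_\rho$. Hence $\rho$ is attached to $m$, and every $p\in\cP$ dividing $\xi_\rho$ belongs to $\cE(m)$. But we have just found such primes for which $(m,p)$ is marked. This is a contradiction.
\end{proof}
\begin{lemma}\label{minor}
Let $\cN$ be the set of $n\le X$ such that $n^*\nmid\xi_\rho$ for all $\rho\in\cR_0$. Then
\[
\sum_{n\in\cN}f(n)e\Big(\frac{hx}n\Big)\ll X\LL^{-1+\varepsilon}.
\]
\end{lemma}
\begin{proof}
Let $\cU$ be the set of $Z$-smooth integers $u\le U$ that have at least $w+1$ prime factors above $Y$, none of them repeated. Write $n=um$, where $u$ is the $Z$-smooth part of $n$. By \eqref{s2}, there are $O(X/\LL)$ integers $n\le X$ for which $u>U$, or $m/m^*>V$, or $p^2\mid n$ for some $p>Y$. By \eqref{s1}, the number of the remaining $n$ with $u\notin\cU$ is
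\[
\ll\frac{X}{\log Z}(\log Y)(\log\LL)^w\ll X\LL^{-1+\varepsilon}.
\]
It is therefore enough to bound the sum, over $m\le X$ with $m/m^*\le V$ and $m^*\nmid\xi_\rho$ for all $\rho\in\cR_0$, of
\begin{equation}\label{inner}
\bigg|\sum_{u\in\cU,\ u\le W}f(u)e\Big(\frac{h\lfloor x/m\rfloor}{u}\Big)\bigg|,\qquad W:=\lfloor\min(U,X/m)\rfloor .
\end{equation}
Here we have replaced $x/m$ by its integer part, at a total cost of $O(X\LL/Y)$.

Write $u=vpq_1\cdots q_w$, where $p<q_1<\dots<q_w$ are the $w+1$ largest prime factors of $u$, and sort the terms according to $v$ and the range $(P,2P]$ containing $p$. The sum in \eqref{inner} becomes
\[
\sum_{v\le U}\sum_P\frac Wv\,\frac{|\cP|}{P}\,\sigma_P^w\,F_{v,P,W}(\lfloor x/m\rfloor).
\]
Here $F_{v,P,W}$ is the function of Lemma \ref{large} with $c=f(u)vPq_1\cdots q_w/W$ for the terms that occur, and $c=0$ otherwise. There are at most $U^2\LL$ triples $(v,P,W)$. So, apart from at most $X\LL/U^2$ values of $m$, all these functions are smaller than $\delta$ in modulus at $\lfloor x/m\rfloor$. The exceptional $m$ contribute at most $X\LL/U$ in all. For the others, \eqref{inner} is $\ll\delta\LL(\log\LL)^{w+1}X/m$, and the sum of this over $m$ is $O(X/\LL)$.
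\end{proof}

\section{An inverse theorem for reciprocal phases}
We continue with the notation of Section 2. Put
\[
\cG:=\{n\le X:\ B<n/n^*\le V\},\qquad\cR_1:=\{\rho\in\cR_0:\ s\le B,\ |\rho|\le BX\}.
\]
For $\rho\in\cR_0$, let $\cN_\rho:=\{n\in\cG:n^*\mid\xi_\rho\}$. Since $B<D$, this set contains $\cM_\rho\cap\cG$. Let $\cN'_\rho:=\cN_\rho\setminus\cM_\rho$ if $\rho\in\cR_1$, and let $\cN'_\rho:=\cN_\rho$ otherwise.
\begin{lemma}\label{bil}
For each $\rho\in\cR_0$,
\[
\sum_{n\in\cN'_\rho}f(n)e\Big(\frac{hx}n\Big)\ll X\LL^{-7}.
\]
\end{lemma}
\begin{proof}
Write $\xi=\xi_\rho$ and $n=um$ with $m=n^*$. Then $m\mid\xi$, $(m,su)=1$ and $n/(n,\xi)=u/(u,\xi)$. With a bar now denoting the inverse modulo the denominator,
\[
\frac xn\equiv\frac{\xi\bar m}{su}+\frac{\rho}{um}\pmod1 .
\]
Split the range of $u$ into at most $\LL$ intervals $(W,2W]$ with $B\le W\le V$. Let $\Sigma$ be the contribution of one of them, and put $M:=X/W$. We apply the Cauchy--Schwarz inequality in $m$ and then drop all conditions on $m$ except $um\le X$ and $(m,su)=1$. This gives $|\Sigma|^2\le M\sum_{u_1,u_2}|T(u_1,u_2)|$, where
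\[
T(u_1,u_2):=\sum_{\substack{m\le X/\max(u_1,u_2)\\(m,su_1u_2)=1}}e\Big(\frac{h\xi(u_2-u_1)\bar m}{su_1u_2}\Big)e\Big(\frac\theta m\Big),\qquad\theta:=h\rho\Big(\frac1{u_1}-\frac1{u_2}\Big).
\]
If $\rho\in\cR_1$, only those $u_i$ with $u_i/(u_i,\xi)>B$ occur.

Let $q$ be the reduced denominator of $h\xi(u_2-u_1)/(su_1u_2)$. The first factor in $T$, together with the coprimality condition, has period $su_1u_2=X^{o(1)}$. By the evaluation of Ramanujan's sum, its mean has modulus at most $1/\varphi(q)$. The second factor has total variation at most $X^{1/2+o(1)}$ on $[\sqrt X,\infty)$, since $|\theta|\le X^{1+o(1)}$. Partial summation and the first derivative test for integrals now yield
\[
T(u_1,u_2)\ll\frac1{\varphi(q)}\min\Big(M,\frac{M^2}{|\theta|}\Big)+X^{2/3}.
\]
Thus $T(u_1,u_2)\ll M\LL^{-16}$ unless
\begin{equation}\label{exc}
q\le\LL^{17}\qquad\text{and}\qquad|\theta|\le M\LL^{16}.
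\end{equation}

We claim that, for each $u_1$, only $O(W\LL^{35}/B)$ values of $u_2$ satisfy \eqref{exc}. If $|\rho|>BX$, the second inequality gives $|u_1-u_2|\le4W\LL^{16}/B$, which is enough. Otherwise one of the numbers $s$ and $u_1/(u_1,\xi)$ exceeds $B$; call it $d$. Since $su_1\mid qh\xi(u_2-u_1)$ and $(s,\xi)=1$, we have $d\mid qh(u_2-u_1)$. For each $q\le\LL^{17}$, this confines $u_2$ to one class to a modulus at least $B/\LL^{18}$, and the claim follows. Hence $|\Sigma|^2\ll M^2W^2\LL^{-16}$, which proves the lemma.
\end{proof}
\begin{proof}[Proof of Theorem \ref{inv}]
Let $\cR$ consist of those $\rho\in\cR_1$ with $\lambda(\rho)\ge\eta\log\LL$. These fractions satisfy \eqref{rcond}, and $|\cR|<2/\eta$ by Lemma \ref{few}.

By \eqref{s1} and \eqref{s2}, all but $O(X\LL^{-1+\varepsilon})$ integers $n\le X$ lie in $\cG$. By \eqref{delta}, two different sets $\cN_\rho$ have at most $VX^{o(1)}$ common elements. So, with $O(X\LL^{-1+\varepsilon})$ omissions and repetitions, the integers up to $X$ are partitioned into the sets
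\[
\cN,\qquad\cN'_\rho\ \ (\rho\in\cR_0),\qquad\cM_\rho\cap\cG\ \ (\rho\in\cR_1\setminus\cR),\qquad\cM .
\]
Sets of the first two kinds are covered by Lemmas \ref{minor} and \ref{bil}, since $|\cR_0|\le\LL^6$. It remains to show that
\begin{equation}\label{thin}
\sum_{\rho\in\cR_1\setminus\cR}|\cM_\rho\cap\cG|\ll X\LL^{-1+\varepsilon}.
\end{equation}

At most $\LL^{13}$ primes $p>D$ divide $\xi_\rho$ for two different $\rho\in\cR_1$. The multiples of these primes, the multiples of squares of primes $p>D$, and the integers $n\le\sqrt X$ together contribute $O(X/\LL)$ to \eqref{thin}. Every other $n\in\cM_\rho\cap\cG$ satisfies
\[
\LL\ll\log n^*=\sum_{p\mid n,\ p>D}\log p .
\]
For each $p$ in this sum we can write $n=apk$ with $a\le B$ and $pk\mid\xi_\rho$, and $p$ determines $\rho$. Counting $k$ by \eqref{s3}, we find that these $n$ contribute
\[
\ll\frac1\LL\sum_{a\le B}\ \sum_{p\le X/a}\frac{X\LL^{\eta}\log p}{ap\log(2X/ap)}\ll X\LL^{-1+\eta}(\log\LL)^2 .
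\]
This proves \eqref{thin}.
\end{proof}

\section{A variant of Hal\'asz's inequality}
On $\cM_\rho$, the phase $x/n$ depends essentially on the size of $n$ and on its residue class to a small modulus $q$. Consider the group of pairs $\gamma=(b,t)$ with $b\in(\mathbb Z/q\mathbb Z)^\times$ and $t>0$. Let $d\gamma$ be the product of the uniform probability measure in $b$ and the measure $dt/t$. For $(n,q)=1$, put $n\gamma:=(nb,nt)$.

The following lemma is proved by Hal\'asz's method \cite{hal}. The use of the Brun--Titchmarsh inequality to treat all characters and frequencies at once follows Granville, Harper and Soundararajan \cite{ghs}.
\begin{lemma}\label{halasz}
Let $A\ge1$ and $q\le\LL^A$. Let $f$ be multiplicative, with $|f|\le1$ and $f(n)=0$ for $(n,q)>1$. Let $|G(b,t)|\le1$, where $G$ vanishes unless $\frac12<t\le1$ and has total variation at most $\LL^A$ in $t$ for each $b$. For characters $\chi$ modulo $q$, put
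\[
F(z,\chi):=\sum_{n=1}^\infty\frac{f(n)\chi(n)}{n^z},\qquad\widetilde G(z,\chi):=\int G(\gamma)\overline\chi(b)t^z\,d\gamma,
\]
and let $H(\alpha)$ be the supremum of $|F(z,\chi)\widetilde G(z,\chi)|$ over all $\chi$ and all $z$ with $\operatorname{Re}z=1+\alpha$. Then
\[
\sum_nf(n)G(n,n/X)\ll_A\frac X\LL\bigg((\log\LL)^2+\sum_{1\le2^j\le\LL}H(2^{-j})\bigg).
\]
\end{lemma}
\begin{proof}
We first replace $G(b,t)$ by the mean of $G(b,te^u)$ over $0\le u\le\LL^{-A-1}$. This changes the sum by $O(X/\LL)$ and does not increase $|\widetilde G|$ for $\operatorname{Re}z>0$. The new function is supported in $\frac14<t\le1$ and has Lipschitz constant $O(\LL^{A+1})$ in $\log t$. Put
\[
S(\gamma):=t\sum_nf(n)G(n\gamma).
\]
Then $|S|\le1$, $S$ vanishes for $t>1$, and $S$ too has Lipschitz constant $O(\LL^{A+1})$ in $\log t$. We have to bound $XS(1,1/X)$.

Let $T:=\LL^{A+2}$ and $y:=(qT)^3$. The difference between $f(n)\log n$ and $\sum_{pk=n}f(p)f(k)\log p$ is bounded on average in modulus, and $\log n=\log(1/t)+O(1)$ in the sum defining $S$. Hence, for $t\le1$,
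\begin{equation}\label{logid}
S(\gamma)\log\frac1t=S_1(\gamma)+O(\log\LL),\qquad S_1(\gamma):=\sum_{p>y}\frac{f(p)\log p}{p}S(p\gamma).
\end{equation}
By the Brun--Titchmarsh inequality, for all $b$ and all $v>0$,
\begin{equation}\label{bt}
\sum_{\substack{v<p\le ve^{1/T},\ p>y\\ p\equiv b\ (\mathrm{mod}\ q)}}\frac{\log p}{p}\ll\frac1{\varphi(q)T}.
\end{equation}
Since $S$ varies by $O(1/\LL)$ when $\log t$ varies by $1/T$, it follows from \eqref{logid} and \eqref{bt} that
\begin{equation}\label{stepa}
\LL\,|S(1,1/X)|\ll\log\LL+\int_{1/X\le t\le1}|S(\gamma)|\,d\gamma .
\end{equation}

Now let $1/\LL\le\alpha\le1$ and $z=1+\alpha+i\tau$. The integral $\int S_1(\gamma)\overline\chi(b)t^{z-1}d\gamma$ equals $F(z,\chi)\widetilde G(z,\chi)J(z,\chi)$, where
\[
J(z,\chi):=\sum_{p>y}\frac{f(p)\chi(p)\log p}{p^z}.
\]
Gallagher's inequality \cite[Theorem 1]{gal1} states that, for absolutely summable $a_n$,
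\[
\int_{-T}^T\Big|\sum_na_nn^{-i\tau}\Big|^2d\tau\ll T^2\int_0^\infty\Big|\sum_{v<n\le ve^{1/T}}a_n\Big|^2\frac{dv}v .
\]
Together with the orthogonality of characters and \eqref{bt}, it shows that, for every interval $I$ of length $T$,
\[
\sum_\chi\int_I|J(z,\chi)|^2d\tau\ll\int_1^\infty\frac{dv}{v^{1+2\alpha}}\ll\frac1\alpha .
\]
Also $\widetilde G\ll\LL^A/|z|$ by partial integration, so that $F\widetilde G\ll1/j$ when $|\tau|\ge jT$ and $j\ge1$. Plancherel's formula therefore gives
\[
\int|S_1(\gamma)|^2t^{2\alpha}d\gamma=\frac1{2\pi}\sum_\chi\int_{-\infty}^\infty|F\widetilde GJ|^2d\tau\ll\frac{H(\alpha)^2+1}{\alpha}.
\]
By \eqref{logid} and the Cauchy--Schwarz inequality, the range $1/\alpha\le\log(1/t)\le2/\alpha$ contributes $O(\log\LL+H(\alpha))$ to the integral in \eqref{stepa}. The range $\log(1/t)\le1$ contributes $O(1)$. Summing over $\alpha=2^{-j}$ completes the proof.
\end{proof}
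\begin{lemma}\label{major}
Let $\rho=r/s$ with $s\le B$ and $\xi:=\xi_\rho>0$. Then
\[
\sum_{n\in\cM_\rho}f(n)\,g\Big(\frac{\xi}{sn}+\frac\theta n\Big)\ll\frac X{\sqrt\LL}
\]
in each of the following cases:

\textup{(i)} $f=\mu$, $g$ is $e$ or $\psi$, and $\theta$ is real with $|\theta|\le2BX$;

\textup{(ii)} $f=1$, $g(t)=\sin2\pi t$, and $\theta=0$.
\end{lemma}
\begin{proof}
Fix $a\le B$. Write $\xi=\xi_1\xi_2$, where $\xi_1$ is composed of primes dividing $a$ and $(\xi_2,a)=1$. The integers with $n/(n,\xi)=a$ are exactly the numbers $n=a\xi_1k$ with $k\mid\xi_2$. Put $q:=sa$. Then $(\xi_2,q)=1$, and
\[
f(n)=f(a\xi_1)f(k),\qquad\frac\xi{sn}\equiv\frac{\xi_2\bar k}{q}\pmod1 .
\]
The terms with $k\le X/(B\LL)$ contribute $O(X/\LL)$ after summation over $a$. We cover the others by ranges $X_1/2<k\le X_1$, where $X_1=2^{-i}X/(a\xi_1)\ge X/(B\LL)$. To each range we apply Lemma \ref{halasz}, with $X_1$ in place of $X$, with $A=122$, with the multiplicative function $f(k)1_{k\mid\xi_2}$, and with
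\[
G(b,t)=g\Big(\frac{\xi_2\bar b}q+\frac\beta t\Big)\quad(\tfrac12<t\le1),\qquad\beta:=\frac{\theta}{a\xi_1X_1}.
\]
Let $z=1+\alpha+i\tau$ with $0<\alpha\le1$.

We begin with $\widetilde G$. The function $g$ has mean zero and bounded variation. Hence $\sum_{c=1}^q\chi(c)g(c/q+u)\ll\sqrt q\log2q$ uniformly in $u$, by the P\'olya--Vinogradov inequality if $\chi$ is non-principal and by M\"obius inversion if it is principal. Thus $\widetilde G\ll q^{-1/3}$. Partial integration in $t$ gives $\widetilde G\ll(1+|\beta|)/|z|$. On the other hand, the Fourier coefficients of $g$ are $O(1/|h|)$, and
\[
\int_{1/2}^1e(h\beta/t)t^{z-1}dt\ll|h\beta|^{-1/2}
\]
by the second derivative test in the variable $\log t$. So $\widetilde G\ll|\beta|^{-1/2}$. The last two bounds for $\widetilde G$ imply that $\widetilde G\ll|z|^{-1/3}$, and hence
\begin{equation}\label{gt}
\widetilde G(z,\chi)\ll(q|z|)^{-1/6}.
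\end{equation}
In case (ii), $G$ is odd in $b$, so $\widetilde G$ vanishes for the principal character.

Next, since $\max(0,\operatorname{Re}u)\le\frac12(|u|+\operatorname{Re}u)$, the Euler product gives
\[
F(z,\chi)\ll\exp\bigg(\sum_{p\mid\xi_2}\operatorname{Re}\frac{f(p)\chi(p)}{p^z}\bigg)\le\exp\bigg(\frac12\sum_p\frac1{p^{1+\alpha}}+\frac12\operatorname{Re}\sum_p\frac{f(p)\chi(p)}{p^z}\bigg).
\]
This is $\ll\alpha^{-1/2}|L(z,\chi)|^{-1/2}$ in case (i) and $\ll\alpha^{-1/2}|L(z,\chi)|^{1/2}$ in case (ii). For $\operatorname{Re}z>1$ we have $1/L(z,\chi)\ll(q|z|)^{1/6}$ for every $\chi$, by the classical zero-free region and Siegel's theorem, and $L(z,\chi)\ll(q|z|)^{1/6}$ for non-principal $\chi$ \cite[Chapters 6, 10 and 11]{mv2}. With \eqref{gt}, this shows that $H(\alpha)\ll\alpha^{-1/2}q^{-1/12}$ in both cases. The sum in the lemma is therefore
\[
\ll\frac X\LL+\sum_{a\le B}\frac X{a\LL}\Big((\log\LL)^2+a^{-1/12}\sqrt\LL\Big)\ll\frac X{\sqrt\LL}.\qedhere
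\]
\end{proof}

\section{The maximal order of the partial sums}
In the proofs of the two theorems, $N$ is a large integer and Theorem \ref{inv} is used with $\varepsilon=\frac14$. For $g$ of period $1$ and $n\le N$, the value $g(x/n)$ is unchanged when $x$ is increased by $N!$. We may thus assume that $x>N^3$, so that $\xi_\rho>0$ for every $\rho\in\cR$ when $X\le N$. Note that
\begin{equation}\label{split}
\frac xn=\frac{\xi_\rho}{sn}+\frac{\theta}{n},\qquad\theta:=\rho+x-\lfloor x\rfloor .
\end{equation}
If $n$ lies in two different sets $\cM_\rho$ and $\cM_{\rho'}$, then $n\mid aa'(rs'-r's)$ for some $a,a'\le B$. There are only $X^{o(1)}$ such $n$, so the overlaps between these sets may be ignored.

For the lower bounds we average over an arithmetic progression, following \cite{hl,mon}. Let $C\equiv1\pmod4$ be a positive integer, and let $x=C(j+\frac14)$ with $j$ uniformly distributed modulo $N!$. For $n\le N$, put $k=(n,C)$ and $a=n/k$. Then $Cj/n$ is uniformly distributed over the multiples of $1/a$ modulo $1$. If $\chi_4$ is the non-principal character modulo $4$, it follows that
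\begin{equation}\label{means}
\mathbb E\,e\Big(\frac xn\Big)=\begin{cases}i\chi_4(n),&a=1,\\0,&a>1,\end{cases}
\qquad\mathbb E\,\psi\Big(\frac xn\Big)=\frac1a\psi\Big(\frac C{4k}\Big)=-\frac{\chi_4(k)}{4a}.
\end{equation}
Let $C_\pm$ be the product of $p^{2N}$ over the primes $p\le N$ with $p\equiv\pm1\pmod4$. Let $A_\pm(y)$ count the squarefree $k\le y$ all of whose prime factors are $\equiv\pm1\pmod4$. By a classical theorem of Landau (see \cite[Chapter II.5]{ten}), $A_\pm(y)\sim c_\pm y/\sqrt{\log y}$ with $c_\pm>0$.

\begin{proof}[Proof of Theorem \ref{main2}]
Take $X=N$. By \eqref{split} and Lemma \ref{major}(i), the integers in $\cM$ contribute $O(X/\sqrt\LL)$ to the sum in \eqref{m2a}. For $g=e$, the others contribute $O(X\LL^{-3/4})$ by Theorem \ref{inv}.

For $g=\psi$, we use Vaaler's approximation \cite{vaa}: for each integer $H\ge1$, there are coefficients $a_h\ll1/|h|$ such that, for all real $t$,
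\[
\bigg|\psi(t)-\sum_{1\le|h|\le H}a_he(ht)\bigg|\le\frac1{2H+2}\sum_{|h|\le H}\Big(1-\frac{|h|}{H+1}\Big)e(ht).
\]
Take $H=\lfloor\LL\rfloor$ and apply Theorem \ref{inv} with $f=\mu$ and with $f=1$. The integers outside $\cM$ then contribute $O(X\LL^{-3/4}\log\LL)$. This proves the upper bound in \eqref{m2a}, and that in \eqref{m2b} follows by partial summation.

Now take $C=C_-$ in \eqref{means}. For squarefree $k\mid C_-$ we have $\mu(k)\chi_4(k)=1$. Hence, for $y\le N$,
\[
\mathbb E\sum_{n\le y}\mu(n)e\Big(\frac xn\Big)=iA_-(y),\qquad\mathbb E\sum_{n\le y}\mu(n)\psi\Big(\frac xn\Big)=-\frac14\sum_a\frac{\mu(a)}aA_-\Big(\frac ya\Big),
\]
where $a$ runs over the integers with no prime factor $\equiv3\pmod4$. As $y\to\infty$, the second expression is asymptotic to
\[
-\frac{c_-}4\prod_{p\not\equiv3\ (\mathrm{mod}\ 4)}\Big(1-\frac1{p^2}\Big)\frac y{\sqrt{\log y}}.
\]
This gives the lower bound in \eqref{m2a}. Partial summation of the mean values gives the one in \eqref{m2b}.
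\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We replace $x$ by $2\pi x$. Taking $C=C_+$ in \eqref{means}, we obtain
\[
\mathbb E\sum_{n\le N}\frac1n\sin\frac{2\pi x}n=\sum_{n\le N,\ n\mid C_+}\frac1n\gg\sqrt{\log N},
\]
which is the lower bound.

For the upper bound, put $T(X):=\sum_{n\le X}\sin(2\pi x/n)$. Call a large $X\le N$ \emph{critical} if the set $\cR$ belonging to $X$ contains a fraction with $|\rho|>X/\LL^2$. If $X$ is not critical, then omitting $\theta/n$ from \eqref{split} changes the sum over $\cM_\rho$ by $O(X/\LL)$. Theorem \ref{inv} and Lemma \ref{major}(ii) then give
\begin{equation}\label{tx}
T(X)\ll X/\sqrt{\log X}.
\end{equation}

Let $X_0\le N$ be large, and let $X\in[\sqrt{X_0},X_0]$ be critical. By \eqref{rcond}, the fraction responsible has $|r|,s\le X_0^2$ and satisfies
\[
\sum_{p\le X_0,\ p\mid\xi_\rho}\frac1p\ge\frac1{40}\log\log X_0,\qquad|\rho|(\log X_0)^{-60}\le X\le|\rho|(\log X_0)^2 .
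\]
By Lemma \ref{few}(ii), applied at $X_0$, there are $O(1)$ such fractions. So the critical $X$ in $[\sqrt{X_0},X_0]$ lie in $O(1)$ intervals, whose measure with respect to $dX/X$ is $O(\log\log X_0)$. We use this for $X_0=N,N^{1/2},N^{1/4},\dots$. Applying the trivial bound $|T(X)|\le X$ on these intervals and \eqref{tx} elsewhere, we find that
\[
\sum_{n\le N}\frac1n\sin\frac{2\pi x}n=\frac{T(N)}N+\int_1^N\frac{T(X)}{X^2}\,dX\ll\sqrt{\log N}+(\log\log N)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We bound $Q(2\pi x)$ for large $x$, and may suppose that $\varepsilon<\frac12$. Apply Theorem \ref{inv} with
\[
\exp\big((\log x)^\varepsilon\big)\le X\le x(\log x)^{-61}.
\]
A fraction with $s\le B$ and $|\rho|\le BX$ then has $0<\xi_\rho\le x^2$. Hence $\lambda(\rho)\le\log\log\log x+O(1)$, which is incompatible with \eqref{rcond}. So $\cR$ is empty, and $\sum_{n\le X}e(x/n)\ll X(\log X)^{-1+\varepsilon}$. By partial summation, the terms of $Q(2\pi x)$ with $n$ in the above range contribute $O((\log x)^\varepsilon)$. The remaining terms contribute $O((\log x)^\varepsilon)$ as well, since $|\sin t|\le\min(1,|t|)$.
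\end{proof}

\section{Open problems}
We end with three questions that the above results leave unanswered.

1. Do the suprema in Theorems \ref{main1} and \ref{main2}, divided by their orders of magnitude, tend to limits? If so, what are the limits, and is $4$ the best modulus in the construction of Section 5?

2. Theorem \ref{main1} suggests that $Q(x)\ll\sqrt{\log\log x}$. To prove this one would have to control the terms with $n$ larger than every power of $\log x$. Our method finds no cancellation among the integers that have only a bounded number of large prime factors. Can their contribution be estimated?

3. In the same way, \eqref{m2b} suggests that Theorem \ref{tmon} is best possible, contrary to the conjecture $E(x)=\Omega_\pm(x\log\log x)$ of \cite{mon}. Is it true that $E(x)=o(x\log\log x)$?

\end{document}
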